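\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\VolD}{\mathrm{VolD}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\begin{document}

\title{Realizing higher Dehn functions and volume distortion functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which functions above a fixed polynomial occur as higher-dimensional filling invariants of groups. For $k\ge3$, a computable function in this range is the $k$-dimensional Dehn function of a group of type $F_{k+1}$ if and only if it is equivalent to a superadditive function. The same condition characterizes volume distortion functions. No bound on the time needed to compute the function is required, which is false for ordinary Dehn functions. For groups of type $FP_{k+1}$ with $k\ge2$, we obtain the corresponding classification with no computability assumption at all.
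\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Suppose a group $G$ acts freely and cocompactly on a $k$-connected complex. We can ask how much volume is needed to fill a $k$-sphere of volume $n$ by a ball, or a $k$-cycle of volume $n$ by a chain. The answers are the $k$-dimensional Dehn function $\delta^{(k)}_G$ \cite{awp} and the filling volume function $FV^{k+1}_G$. If $G$ sits inside a larger group $\Gamma$, we can also compare fillings in $G$ with fillings in $\Gamma$. This gives the volume distortion function $\VolD^{k+1}_{(\Gamma,G)}$ of Bennett \cite{bennett}, which extends Gersten's area distortion \cite{gersten}. This paper asks which functions arise in these ways.

For ordinary Dehn functions the answer is governed by computational complexity. Sapir, Birget and Rips \cite{sbr} realize every superadditive $f(n)>n^4$ that can be computed in time $O(f(n)^{1/4})$, and Ol'shanskii \cite{olshanskii} treats many functions between $n^2$ and $n^4$. Some restriction on time is unavoidable, because every Dehn function is equivalent to the time function of a nondeterministic Turing machine \cite[Theorem 1.1]{sbr}.

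In higher dimensions, what has been available is a supply of examples. Brady, Bridson, Forester and Shankar \cite{bbfs} and Brady and Forester \cite{bf} realize dense sets of exponents. Barnard, Brady and Dani \cite{bbd} realize towers of exponentials, and Young \cite{young} shows that $\delta^{(k)}$ need not have a recursive upper bound when $k\ge3$. Bennett \cite{bennett} computes volume distortion in abelian-by-cyclic groups. We prove a general realization theorem, and its hypothesis is also necessary. Call $f$ \emph{superadditive} if $f(m+n)\ge f(m)+f(n)$ for all $m,n$.

\begin{theorem}\label{mainF}
For each $k\ge3$ there is a number $d$ such that the following are equivalent for every computable nondecreasing function $f\succeq n^d$.
\begin{itemize}
\item[(i)] $f$ is equivalent to a superadditive function.
\item[(ii)] $f\asymp\delta^{(k)}_G$ for some group $G$ of type $F_{k+1}$.
\item[(iii)] $f\asymp\VolD^{k+1}_{(\Gamma,G)}$ for some groups $G\subset\Gamma$ of type $F_{k+1}$.
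\end{itemize}
\end{theorem}

There are only countably many finitely presented groups, so some assumption such as computability is needed here. The homological invariants make sense for all groups of type $FP_{k+1}$, and in that class it can be dropped.

\begin{theorem}\label{mainFP}
For each $k\ge2$ there is a number $d$ such that the following are equivalent for every nondecreasing function $f\succeq n^d$.
\begin{itemize}
\item[(i)] $f$ is equivalent to a superadditive function.
\item[(ii)] $f\asymp FV^{k+1}_G$ for some group $G$ of type $FP_{k+1}$.
\item[(iii)] $f\asymp\VolD^{k+1}_{(\Gamma,G)}$ for some groups $G\subset\Gamma$ of type $FP_{k+1}$.
\end{itemize}
\end{theorem}

If $n^\alpha$ is an ordinary Dehn function, then the digits of $\alpha$ can be computed in triply exponential time \cite{sbr}. Not every computable real has this property, so we obtain a sharp contrast between low and high dimensions.

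\begin{cor}
Let $k\ge3$. For every computable real $\alpha\ge d$, the function $n^\alpha$ is the $k$-dimensional Dehn function of a group of type $F_{k+1}$. In particular, there are $k$-dimensional Dehn functions $n^\alpha$ that are not the Dehn function of any finitely presented group.
\end{cor}

The exponent $d$ depends only on $k$. We do not estimate it, and we prove nothing about functions below $n^d$.

The reason for the contrast is that a computation can be carried out in dimensions too low to contribute any volume. Our groups contain $k$-spheres $y_m$ of volume about $|m|^k$, one for each odd integer $m$. The sphere $y_m$ can always be moved to $y_{3m}$. It can be filled directly only when $m$ belongs to a prescribed set $S$, and membership in $S$ is recorded by whether certain loops close up. Thus the filling volume of $y_m$ is governed by the first element of $S$ in the sequence $m,3m,9m,\dots$. We build these groups and prove Theorem~\ref{mainFP} in \S\S\ref{construction}--\ref{proofFP}. In \S\ref{fp} we make the loops close up as a consequence of finitely many relations, adding only cells of dimension at most three.

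The switches come from Leary's generalized Bestvina--Brady groups \cite{learyFP,bb}, which Leary combined with Higman's embedding method in \cite{learysub}. Brady, Kropholler and Soroko \cite{bks} studied their homological Dehn functions. Lemma~\ref{level} adapts the pushing argument of \cite{abddy}, and Lemma~\ref{Y} is a version of the Kan--Thurston construction \cite{kt,learyKT}. Our stable letters are modelled on Higman's rope trick \cite{higman}. The use of commuting copies to move a cycle cheaply follows the treatment of Heisenberg groups in \cite{os}. The machine in \S\ref{fp} uses the encodings of Minsky \cite{minsky} and Conway \cite{conway}.

\section{Background}

\subsection{Definitions}

We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\asymp g$ if $f\preceq g\preceq f$. Fix $k\ge2$. The letter $C$ denotes a constant that may depend on the groups under discussion and may change from line to line. A \emph{polynomial} bound always has exponent depending only on $k$.

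A \emph{model} for a group $G$ is an augmented chain complex of finitely generated based free $\Z G$-modules whose reduced homology vanishes in degrees at most $k$. A group has a model exactly when it is of type $FP_{k+1}$. It is of type $F_{k+1}$ exactly when it is also finitely presented \cite[VIII.7]{brown}. Translates of basis elements are called cells, and $\|c\|$ is the $\ell^1$-norm of a chain $c$. For a $k$-cycle $z$, put $FV(z)=\min\{\|c\|:\partial c=z\}$, and let
$$FV_G^{k+1}(n)=\max\{FV(z):\|z\|\le n\}.$$
This is finite \cite{fmp}. If $G\subset\Gamma$ and $\iota$ is an equivariant augmentation-preserving chain map between models, let
$$\VolD^{k+1}_{(\Gamma,G)}(n)=\max\{FV_G(z):\|z\|+FV_\Gamma(\iota z)\le n\}.$$
When $\iota$ is the inclusion of a subcomplex, the term $\|z\|$ is redundant up to equivalence, and this is the function of \cite{bennett}.

Equivariant maps of finitely generated free modules are bounded. So, by the comparison theorem for resolutions, neither function depends on these choices up to $\asymp$. Clearly $\VolD^{k+1}_{(\Gamma,G)}\le FV^{k+1}_G$. For $k\ge3$ and $G$ of type $F_{k+1}$, it is known that $\delta_G^{(k)}\asymp FV_G^{k+1}$; see \cite{abdy} and the references there.

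\begin{lemma}\label{super}
If $G$ is infinite, then $FV^{k+1}_G$ and $\VolD^{k+1}_{(\Gamma,G)}$ are superadditive.
\end{lemma}

\begin{proof}
Given cycles $z_1,z_2$, choose $g\in G$ so that no connected chain of norm at most $FV(z_1)+FV(z_2)$ meets both $z_1$ and $gz_2$. A minimal filling of $z_1+gz_2$ then splits, so $FV_G(z_1+gz_2)=FV_G(z_1)+FV_G(z_2)$. The norm and $FV_\Gamma$ are subadditive.
\end{proof}

We also need Gromov's filling radius theorem \cite[\S4.3]{gromov}. It says that a Lipschitz $k$-cycle of mass $V$ in an $L^\infty$-space bounds within distance $c_kV^{1/k}$ of its support. For a pseudometric space $M$, let $\mathcal R_*(M)$ be the chain complex whose basis consists of the ordered tuples of points of $M$.

\begin{theorem}[Gromov]\label{gromov}
For each $D$ there is a $C$ with the following property. Let $z\in\mathcal R_k(M)$ be a cycle of norm $n\ge1$ whose tuples have diameter at most $D$. Then $z$ bounds a chain whose tuples have diameter at most $Cn^{1/k}$ and have their entries among those of $z$.
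\end{theorem}

To obtain this form, map the entries of $z$ isometrically into $\ell^\infty$ and realize the tuples as affine simplices. Then subdivide Gromov's filling finely and send each vertex to a nearest entry of $z$.

\subsection{Generalized Bestvina--Brady groups}

Call a finite connected flag complex $L$ \emph{admissible} if every vertex link is connected and contains an edge. The Salvetti complex of $L$ is the union of the coordinate tori in $(\R/\Z)^{L^{(0)}}$ spanned by simplices of $L$. The sum of the coordinates defines an infinite cyclic cover $T_L$ with a height function $h$. We normalize $h$ so that edges raise height by $2$ and the vertices have heights in the set $\Omega$ of odd integers. There is one vertex at each such height.

The link of a vertex is the complex $\Sph(L)$ obtained by replacing each vertex $x$ of $L$ by a pair $x^\pm$. Forgetting signs gives a retraction $r:\Sph(L)\to L$. For admissible $L$, this is an isomorphism on $\pi_1$.

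For $S\subset\Omega$, remove from $T_L$ the vertices whose heights are not in $S$. Let $G_L(S)$ be the fundamental group of the result, and let $\X_L(S)$ be the completion of its universal cover.

\begin{theorem}[Leary \cite{learyFP}]
The space $\X_L(S)$ is a CAT(0) cube complex. The group $G_L(S)$ acts on it with quotient $T_L$, freely away from the vertices. The link of a vertex $v$ is $\Sph(L_v)$, and its ascending and descending links are copies of $L_v$. If $h(v)\in S$, then $L_v=L$. Otherwise $L_v$ is the universal cover $\widetilde L$, and the stabilizer of $v$ is its deck group.
\end{theorem}

So $G_L(S)$ acts freely and cocompactly on the level set $X_L(S)=h^{-1}(0)$, a polyhedral complex of dimension $\dim L$. By the Morse lemma of \cite{bb}, the level set is connected. It is acyclic if $L$ and $\widetilde L$ are, and it is simply connected if $S=\emptyset$. In particular $G_L(\emptyset)$ is finitely presented. Let $\Pi_m\subset G_L(\emptyset)$ be the image of the fundamental group of the link at height $m$. By van Kampen's theorem,
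\begin{equation}\label{pres}
G_L(S)=G_L(\emptyset)/\langle\!\langle\,\Pi_m:m\in S\,\rangle\!\rangle.
\end{equation}

Every cube of positive dimension lies in a unique \emph{sheet}. This is a flat subcomplex of the same dimension whose link at each vertex $v$ is $\Sph(\sigma)$ for some simplex $\sigma$ of $L_v$. It is obtained by lifting a coordinate torus. The sheet of a face is contained in the sheet of the cube.

Call a map $\lambda:\Omega\to\Omega$ \emph{affine of slope $p$} if $\lambda(2M+1)=2(pM+p')+1$ for integers $p\ge1$ and $p'$.

\begin{lemma}\label{embed}
Let $L'\subset L$ be a full, $\pi_1$-injective subcomplex, with both admissible. Let $\lambda$ be affine of slope $p$, and put $S'=\lambda^{-1}(S)$. Then there are an injection $G_{L'}(S')\to G_L(S)$ and an equivariant embedding $\X_{L'}(S')\to\X_L(S)$ that multiplies distances by $p$ and acts on heights by $\lambda$. The injection is induced by a homomorphism $G_{L'}(\emptyset)\to G_L(\emptyset)$ that takes $\Pi_m$ to a conjugate of the image of $\pi_1L'$ in $\Pi_{\lambda(m)}$.
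\end{lemma}

\begin{proof}
Multiplication by $p$ on the torus lifts to a map $T_{L'}\to T_L$ that acts on heights by $\lambda$. It is locally a homothety onto a convex subset, since on links it is the inclusion of a full subcomplex.

A point that is not a vertex may map to a vertex. Its link is then $\Sph(\mathrm{St})$, where $\mathrm{St}$ is the closed star of a simplex of $L'$. As $\mathrm{St}$ is contractible, this link maps trivially to $\pi_1\Sph(L)$. By van Kampen's theorem we therefore obtain the stated homomorphisms, together with an equivariant map of completed universal covers.

On links, this map is still the inclusion of a full subcomplex, because $L'$ is full and $\pi_1$-injective. After rescaling it is a local isometry of CAT(0) spaces, and hence an embedding \cite[II.4.14]{bh}. The actions are free away from the vertices, so the homomorphism is injective.
\end{proof}

\section{General theory}

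\subsection{A flag complex}

We need a complex in which a sphere bounds, although its lifts to the universal cover do not.

\begin{lemma}\label{Y}
There is an admissible complex $Y$ with disjoint full subcomplexes $O,K_1,\dots,K_u$ such that:
\begin{itemize}
\item[(i)] $Y$ is acyclic, and $O$ is the join of $k+1$ copies of $S^0$;
\item[(ii)] attaching a $(k+1)$-ball to $Y$ along $O$ gives a space homotopy equivalent to a compact nonpositively curved complex;
\item[(iii)] each $K_i$ is admissible, two-dimensional, acyclic, aspherical and $\pi_1$-injective, and the groups $\pi_1K_i$ normally generate $\pi_1Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K$ be a finite, acyclic, nonpositively curved square complex with $\pi_1K\ne1$; such a complex is constructed in \cite{learyKT}. Let $K^+$ be $K$ with an interval attached at one end. Let $\gamma:[0,\ell]\to K^+$ be an essential locally geodesic loop based at the free end $*$.

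We define local isometries $Z_j\to U_j$ of compact nonpositively curved complexes. Start with a closed geodesic $Z_1\to U_1=K$, and put
$$Z_{j+1}=U_j\cup(Z_j\times[0,\ell])\cup U_j,\qquad U_{j+1}=U_j\cup(Z_j\times K^+).$$
Here the two ends of $Z_j\times[0,\ell]$, and the subspace $Z_j\times\{*\}$, are attached by the map $Z_j\to U_j$. These spaces are nonpositively curved by \cite[II.11.13]{bh}. The identity on each copy of $U_j$, together with $\mathrm{id}\times\gamma$, gives a local isometry $Z_{j+1}\to U_{j+1}$.

By induction and the Mayer--Vietoris sequence, $U_j$ is acyclic and $Z_j$ has the homology of $S^j$. Also by induction, $\pi_1U_j$ and $\pi_1Z_{j+1}$ are normally generated by finitely many $\pi_1$-injective images of $K$.

The space $Z_{k+1}$ has an open subset $Z_1\times(0,\ell)^k$, on which its fundamental class has local degree $\pm1$. Removing an open ball from this subset leaves an acyclic space $Y_0$ with the same fundamental group.

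By elementary expansions, replace $K$ by a homotopy equivalent two-complex without local cut points, and give it a flag triangulation. Attach to $Y_0$ the mapping cylinders of the maps from this complex, and that of a homeomorphism from $O$ to the boundary of the ball. Then take the product with an interval, which removes all local cut points. Triangulate so that the free ends $O,K_1,\dots,K_u$ are disjoint subcomplexes with their given triangulations. Finally, subdivide barycentrically relative to their union. The result is flag and contains these subcomplexes as full subcomplexes.
\end{proof}

Attaching balls to all the lifts of $O$ makes $\widetilde Y$ contractible, and CAT(0) groups have polynomial filling functions in all dimensions. This has the following consequence.
\begin{itemize}
\item[($*$)] In $\widetilde Y$, every reduced $j$-cycle with $j<k$ bounds, and every $k$-cycle is homologous to a unique integer combination of lifts of $O$. For $1\le j\le k$, the chain and the coefficients involved are polynomially bounded in the norm of the cycle.
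\end{itemize}

\subsection{Fillings in level sets}

Fix $S\subset\Omega$, and put $E=G_Y(S)$ and $X_E=X_Y(S)$. Since $O$ is simply connected, $P=G_O(S)$ does not depend on $S$. It is the finitely presented Stallings--Bieri subgroup of the product $B$ of $k+1$ free groups of rank two. The space $\B=\X_O(S)$ is the corresponding product of trees. We subdivide $\B$ along its even levels, so that $B$ acts cellularly and the level set $X_P$ is a subcomplex. By Lemma~\ref{embed}, $P\subset E$ and $X_P\subset X_E$. Distances in a level set are always measured in the ambient CAT(0) space unless we say otherwise.

For a vertex $v$, there is a scaled copy of $L_v$ in the level set. It sends a point with barycentric coordinates $(t_x)$ in a simplex $\sigma$ to the point $v-\frac{h(v)}2\sum t_xe_x$ in the sheet of $\sigma$, where the $e_x$ are the coordinate vectors. Let $q_v$ be the induced chain map. It multiplies norms of $j$-chains by at most $C|h(v)|^j$, and its image lies within $C|h(v)|$ of $v$.

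Choose a basepoint $o\in X_P$ on an edge of $\B$. Let $v_m$ be the vertex of height $m$ on the sheet of that edge, and put
$$y_m=q_{v_m}(O).$$
This $k$-cycle is the image of a $C|m|$-Lipschitz map $O\to X_P$ that sends a fixed vertex to $o$. For odd $p>0$, Lemma~\ref{embed} with $\lambda(m)=pm$ gives an injection $\phi_p:P\to P$. It also gives an equivariant cellular homothety of $X_P$, again written $\phi_p$, that fixes $o$ and satisfies $\phi_py_m=y_{pm}$.

\begin{lemma}\label{level}
Let $z$ be a reduced $j$-cycle in $X=X_P$ or $X_E$, with $j\le k$, supported in a ball of radius $R\ge1$. Then $z=\partial c+y$, where $y=0$ if $j<k$, and $y$ is a signed sum of translates of cycles $y_m$ with $|m|\le CR$ if $j=k$. Both $c$ and these translates lie within $CR$ of $z$. If $j\ge1$, then $\|c\|$ and the number of terms of $y$ are polynomially bounded in $R+\|z\|$.
\end{lemma}

\begin{proof}
Let $\X$ be the ambient cube complex. Subdivide it along $X$ and along small copies of the vertex links. Let $\X^\circ$ be the complement of the open cones on these links.

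We first define a chain map $q:C_*(\X^\circ)\to C_*(X)$. It is the identity on $X$, and it is $q_v\circ r$ on the link of $v$. Any other cell $\tau$ lies in the interior of a cube, with sheet $\Sigma$. By induction on dimension, $q(\partial\tau)$ is a cycle in the Euclidean space $\Sigma\cap X$, and we fill it there by coning. If $\tau$ has height about $H$, then $q(\tau)$ lies within $C(|H|+1)$ of $\tau$ and has norm polynomial in $|H|$.

Next, cone off $z$ by geodesics in $\X$. This takes place in a finite convex subcomplex. The Federer--Fleming deformation theorem gives a cellular filling $c_0$ of norm at most $CR\|z\|$ within distance $CR$ of $z$. Write $c_0$ as the sum of a chain $c^\circ$ in $\X^\circ$ and cones on chains $z_v$ in the links. Since $z$ misses the vertices, each $z_v$ is a reduced cycle. Moreover $z=\partial c^\circ+\sum z_v$, and applying $q$ gives
$$z=\partial q(c^\circ)+\sum_vq_v(rz_v).$$

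Each $L_v$ is $O$, $Y$ or $\widetilde Y$. So by Lemma~\ref{Y} and ($*$), the cycle $rz_v$ bounds in $L_v$, up to copies of $O$ when $j=k$. For $j\ge1$ the bounds are polynomial. Now apply $q_v$. The group is transitive on the vertices of each height, and the stabilizer of $v$ is transitive on the lifts of $O$ in $L_v$. Hence $q_v$ takes each lift of $O$ to a translate of $\pm y_{h(v)}$.
\end{proof}

For a $k$-cycle $z$, the class of $rz_v$ in $H_k(L_v)$ does not depend on $c_0$, because $\X$ is contractible. Suppose that $X=X_P$, or that $X=X_E$ and $m\notin S$. At a vertex of height $m$, this class is a unique combination of lifts of $O$. Let
$$\mu_m(z)\in\F_2$$
be the sum of its coefficients, summed over all vertices of height $m$. The function $\mu_m$ is additive, is invariant under the group, and vanishes on boundaries in $X$.

\begin{lemma}\label{mu}
\begin{itemize}
\item[(a)] $\mu_m(y_{m'})$ is $1$ if $m=m'$ and $0$ otherwise.
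\item[(b)] If $\mu_m(z)\ne0$, then $z$ has diameter at least $|m|/C$.
\item[(c)] If $z$ lies in $X_P$ and $\mu_m(z)\ne0$, then every filling of $z$ in $\B$ has norm at least $|m|^{k+1}/C$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), fill $y_{m'}$ by its cone from $v_{m'}$. At the apex, the link of this cone is $O$. At any other vertex the link has a join factor $x^+-x^-$, which $r$ sends to zero. Part (b) follows from the bound on the support of $c_0$.

For (c), we may assume $|m|$ is large. The filling contains a $(k+1)$-cube at a vertex of height $m$. Suppose a cube $e_0\times\dots\times e_k$ of the support misses $X_P$. Then, for each $i$, each of its two faces in direction $i$ is shared with another cube of the support.

Put $\rho=\lfloor|m|/4(k+1)\rfloor$. Moving at most $\rho$ edges in each direction keeps us away from $X_P$. So we may vary $e_0$ along a geodesic of $\rho$ edges in its tree, then vary $e_1$ in the same way for each of these cubes, and so on. This produces $\rho^{k+1}$ distinct cubes of the support.
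\end{proof}

By Lemma~\ref{level}, the translates of the $y_m$ generate $H_k(X_P)$. It follows from (a) that the inclusion $X_P\subset X_E$ preserves $\mu_m$ for $m\notin S$. It also follows that
\begin{equation}\label{phimu}
\mu_m(\phi_3z)=\mu_{m/3}(z),
\end{equation}
where the right side is zero if $3\nmid m$.

\subsection{Products}

Consider a product of at most four spaces, each of which is $X_E$, $X_P$ or $\B$. Give it the sum of the ambient metrics. A \emph{standard sphere of height $m$} is a translate of a copy of $\pm y_m$ that lies in a factor $X_E$ or $X_P$ and has all other coordinates equal to $o$.

\begin{lemma}\label{product}
Let $z$ be a reduced $j$-cycle in such a product, with $j\le k$. Then $z=\partial c+y$, where $y=0$ if $j<k$, and $y$ is a sum of standard spheres if $j=k$. We may arrange either one of the following.
\begin{itemize}
\item[(a)] If $z$ has diameter at most $R\ge1$, then $c$ and the spheres lie within $CR$ of $z$, and the heights are at most $CR$ in absolute value.
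\item[(b)] If $j\ge1$, then $\|c\|$, the number of spheres and their heights are polynomially bounded in $\|z\|$.
\end{itemize}
\end{lemma}

\begin{proof}
For one factor, this follows from Lemma~\ref{level}, or from coning in the case of $\B$. For (b) we treat the components of $z$ separately, and a component has diameter at most $C$ times its norm.

In general, translate $z$ so that it passes near the basepoint. In case (b), assume also that it is connected. In each factor define $\eta$ on cells of dimension less than $k$ as follows. For a vertex $\tau$, let $\eta\tau$ be a filling of $\tau-o$. For other cells, let $\eta\tau$ be a filling of $\tau-\eta\partial\tau$. Put $\eta=0$ on $k$-cells.

In case (a), we can keep $\eta\tau$ within $C(1+d(o,\tau))$ of $o$. In case (b), we start with shortest edge paths, and then $\|\eta\tau\|$ is polynomial in the edge-path distance from $o$ to $\tau$.

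In degrees at most $k$ we have $\partial\eta+\eta\partial=1-\rho$. Here $\rho$ sends vertices to $o$, vanishes in degrees $1,\dots,k-1$, and fixes $k$-cycles. On the product, let
$$H=\sum\rho\otimes\dots\otimes\rho\otimes\eta\otimes1\otimes\dots\otimes1,$$
with the usual signs. Then $\partial H+H\partial=1-\rho\otimes\dots\otimes\rho$ in degrees at most $k$. Thus $z-\partial Hz$ is zero if $j<k$, and it is the sum of the projections of $z$ to the factors if $j=k$. Apply the one-factor case to these projections.
\end{proof}

\section{Examples}

\subsection{The construction}\label{construction}

Let $a(0),a(1),\dots$ be any sequence of positive integers. Put
$$r_b=3^{a(b)}5^b,\qquad S=\Omega\setminus\{3^a5^b: b\ge0,\ 0\le a<a(b)\}.$$
Let $E_1=E$ and $E_2=E_3=P$, with level sets $X_1,X_2,X_3$. Put
$$J=E_1\times E_2\times E_3\times B,\qquad X_J=X_1\times X_2\times X_3\times\B.$$
For $l\in P$, let $l_B$ denote its image in the last factor.

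The group $G$ is an HNN extension of $J$ with four stable letters $s_{12},s_{13},s_{23},t$. Each stable letter $s$ has two \emph{active} indices $i,i'$ in $\{1,2,3\}$ and one \emph{passive} index $i''$. It also has maps $f_i:P\to E_i$ and $f_{i'}:P\to E_{i'}$.
\begin{itemize}
\item For $s_{ii'}$, the active indices are $i,i'$, and both maps are inclusions.
\item For $t$, the active indices are $2,3$, with $f_2=\mathrm{id}$ and $f_3=\phi_3$.
\end{itemize}
The edge group is $P\times E_{i''}$. The relations are $s\,\alpha(l,e)\,s^{-1}=\beta(l,e)$, where
$$\alpha(l,e)=e\,l_B,\qquad\beta(l,e)=f_i(l)\,f_{i'}(l)\,e\,l_B.$$
Both maps are injective. There is a retraction $\pi:G\to B$ that kills the $E_i$ and the stable letters.

Let $X_G$ be the associated tree of spaces. Its vertex spaces are copies of $X_J$, and its edge spaces are copies of $X_P\times X_{i''}$, multiplied by an interval. The attaching maps $\alpha,\beta$ are given by the same formulas as above, with $o$ in any unused coordinate. To make $\beta$ cellular, we use an equivariant cellular approximation $X_P\to X_P^3$ to the diagonal that sends each cell $\tau$ into $\tau^3$. Its three projections induce the identity on chains.

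The group $G$ acts freely and cocompactly on $X_G$. A $j$-chain $c$ has a component $c_e\times[0,1]$ over each edge $e$ of the Bass--Serre tree, where $c_e$ is a $(j-1)$-chain in the edge space. If $\partial c$ lies in the vertex spaces, then every $c_e$ is a cycle.

For $g\in J$, let $|g|_J$ be the distance from the basepoint of $X_J$ to its translate by $g$. Give each stable letter length one. For $g\in G$, let $|g|$ be the infimal total length of an expression for $g$ as a product of elements of $J$ and stable letters or their inverses. This defines an invariant pseudometric on $G$. We transfer it to the cells of $X_G$ by assigning a group element to each cell equivariantly. It is bounded above by a multiple of the word metric.

\begin{lemma}\label{undist}
For $g\in J$ we have $|g|_J\le C|g|$.
\end{lemma}

\begin{proof}
Let $w$ be an expression for $g$ of length $\ell$. The $B$-coordinate of $g$ is $\pi(w)$, so it has length at most $\ell$. We show by induction on the number of stable letters that each other coordinate has length at most $3\ell$.

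By Britton's lemma, $w$ is a concatenation of elements of $J$ and pinches $s^{\pm1}w's^{\mp1}$, so it suffices to consider a pinch. Its passive coordinate is that of $w'$. Each active coordinate is either trivial or equal to $f_i(\pi(w'))$, and $f_i$ multiplies lengths by at most $3$.
\end{proof}

Thus the vertex and edge spaces are uniformly quasi-isometrically embedded in $X_G$, with respect to their ambient metrics.

\begin{lemma}\label{tree}
Lemma~\ref{product}(a) holds in $X_G$ for all $j\le k$, and Lemma~\ref{product}(b) holds in $X_G$ for $j=k$. In both cases the standard spheres lie in vertex spaces. In particular, $X_G$ is $(k-1)$-acyclic.
\end{lemma}

\begin{proof}
For $j=0$, follow a nearly shortest expression, applying Lemma~\ref{product}(a) in each vertex space along the way.

Let $j\ge1$. Each $z_e$ is a reduced $(j-1)$-cycle; for $j=1$ this uses the fact that $e$ separates the tree. Fill it by a chain $c_e$ in the edge space, using Lemma~\ref{product}. With suitable signs, $z-\partial\sum c_e\times[0,1]$ is then a sum of cycles in vertex spaces, and we apply Lemma~\ref{product} again. In case (a), diameters are controlled by Lemma~\ref{undist}. In case (b), the polynomial bounds apply because $k-1\ge1$.
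\end{proof}

\subsection{Moving spheres}

Let $y_m^{(i)}$ be the copy of $y_m$ in the factor $X_i$ of the base vertex space, and write $y_m=y_m^{(2)}$. The next lemma shows that the position of a sphere hardly matters, and that two copies of it cancel.

\begin{lemma}\label{move}
Fix a finite generating set for $G$. Each of the following cycles bounds a chain of norm at most $C|m|^{k+1}$:
\begin{itemize}
\item[(a)] $y_m\pm y_m^{(i)}$, for each $i$ and either sign;
\item[(b)] $gy_m-y_m$, for each generator $g$;
\item[(c)] $y_m-y_{3m}$;
\item[(d)] $y_m$, if $m\in S$.
\end{itemize}
Consequently $FV(y_{5^b})\le Cr_b^{k+1}$.
\end{lemma}

\begin{proof}
Write $z\sim z'$ when $z-z'$ has such a filling. In $O^3$, the diagonal is homologous to the sum of the three coordinate spheres. Map a fixed chain that realizes this homology into $X_P^3$, by the product of three copies of the $C|m|$-Lipschitz map that defines $y_m$. After deforming to a cellular chain, we find that for each stable letter
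$$\beta(y_m\times o)\sim f_i(y_m)+f_{i'}(y_m)+\alpha(y_m\times o).$$
The last term lies in $\B$, so $\alpha(y_m\times o)\sim0$ by coning. Crossing the edge space gives $\beta(y_m\times o)\sim0$ as well. Therefore
$$y_m^{(1)}+y_m^{(2)}\sim0,\quad y_m^{(1)}+y_m^{(3)}\sim0,\quad y_m^{(2)}+y_m^{(3)}\sim0,\quad y_m^{(2)}+y_{3m}^{(3)}\sim0.$$
The first three relations give (a), and the fourth then gives (c).

For (b), we may take each generator $g$ to be a stable letter or an element of one factor of $J$. Choose $i$ to be the passive index of $g$ in the first case, and the index of a different factor in the second. Then $gy_m^{(i)}-y_m^{(i)}$ bounds the product of $y_m^{(i)}$ with a path of bounded length. Now use (a).

If $m\in S$, the vertex $v_m$ of $\X_Y(S)$ has $L_{v_m}=Y$. The sphere $O$ bounds in $Y$, and applying $q_{v_m}$ gives $y_m^{(1)}\sim0$. This proves (d).

Finally, move $y_{5^b}$ to $y_{r_b}$ by (c) and fill it by (d). The costs form a geometric series.
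\end{proof}

\subsection{Lower bounds}

For a $k$-cycle $z$ in $X_J$ with projections $z_i$ to $X_i$, put
$$\chi_b(z)=\sum_{i=1}^3\ \sum_{a=0}^{a(b)-1}\mu_{3^a5^b}(z_i)\in\F_2.$$
This is $J$-invariant and vanishes on boundaries in $X_J$. It therefore extends additively to all $k$-cycles supported in the vertex spaces of $X_G$. Note that $\chi_b(y_{5^b})=1$, and that $\chi_b$ vanishes on standard spheres whose height is not of the form $3^a5^b$.

\begin{lemma}\label{lower}
Let $c$ be a $(k+1)$-chain whose boundary lies in the vertex spaces, and suppose $\chi_b(\partial c)\ne0$. Then $c$ has diameter at least $r_b/C$. If $\partial c$ lies in a single vertex space, then $\|c\|\ge r_b^{k+1}/C$.
\end{lemma}

\begin{proof}
Let $u_e$ be the projection of the cycle $c_e$ to the factor $X_P$ of its edge space. The vertex components of $c$ contribute nothing to $\chi_b(\partial c)$. The edge $e$ contributes $\chi_b(\alpha c_e)+\chi_b(\beta c_e)$, and in this sum the two passive projections cancel.

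For an edge of type $s_{ii'}$, the two active projections also cancel. For an edge of type $t$, equation \eqref{phimu} shows that the contribution is
$$\sum_{a=0}^{a(b)-1}\mu_{3^a5^b}(u_e)+\sum_{a=1}^{a(b)-1}\mu_{3^{a-1}5^b}(u_e)=\mu_{r_b/3}(u_e).$$
So $\mu_{r_b/3}(u_e)\ne0$ for some $e$. Lemmas~\ref{mu}(b) and~\ref{undist} give the bound on the diameter.

Projection to $\B$ on the vertex spaces, and zero on the edge cells, defines a $\pi$-equivariant chain map $C_*(X_G)\to C_*(\B)$. Indeed, $\alpha$ and $\beta$ have the same projection to $\B$. This chain map does not increase norms.

Suppose $\partial c$ lies in one vertex space, and let $c'$ be the part of $c$ on the other side of $e$. Then $\partial c'$ is $\pm\alpha c_e$ or $\pm\beta c_e$. So $c'$ projects to a filling in $\B$ of a translate of $\pm u_e$, and Lemma~\ref{mu}(c) applies.
\end{proof}

\subsection{Upper bounds}

A cycle of norm $n$ can have diameter comparable to $n$, whereas $y_m$ has norm about $|m|^k$. To get a sharp bound we must show that only heights up to about $n^{1/k}$ matter.

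\begin{lemma}\label{small}
Every $k$-cycle $z$ in $X_G$ of norm $n\ge1$ is a sum of cycles of diameter at most $Cn^{1/k}$, each lying within $Cn^{1/k}$ of $z$.
\end{lemma}

\begin{proof}
Since $\mathcal R_*(G)$ is acyclic, there is an equivariant chain map $\theta:C_*(X_G)\to\mathcal R_*(G)$. There are finitely many orbits of cells, so $\theta$ is bounded and moves each cell a bounded distance.

By Lemma~\ref{tree} and induction on dimension, there is a chain map $\psi$ in the other direction, defined in degrees at most $k$. It sends a tuple of diameter $R$ to a chain within $C(R+1)$ of that tuple. In the same way, there is a map $\kappa$ that moves cells a bounded distance and satisfies $\partial\kappa+\kappa\partial=1-\psi\theta$ in degrees less than $k$.

For a $k$-cell $\tau$, the chain $\tau-\psi\theta\tau-\kappa\partial\tau$ is a cycle within bounded distance of $\tau$. Summing over the cells of $z$ expresses $z-\psi\theta z$ as a sum of such cycles.

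By Theorem~\ref{gromov}, $\theta z$ is a signed sum of boundaries $\partial\omega$, where each tuple $\omega$ lies near $z$ and has diameter at most $Cn^{1/k}$. Hence $\psi\theta z$ is a signed sum of the cycles $\psi\partial\omega$, and these have the required size.
\end{proof}

\begin{prop}\label{upper}
There is a $d\ge2$, depending only on $k$, such that every connected $k$-cycle $z$ in $X_G$ of norm $n\ge1$ bounds, with
$$FV(z)\le Cn^d+C\sum_{5^b\le Cn^{1/k}}r_b^{k+1}.$$
In particular, $C_*(X_G)$ is a model for $G$.
\end{prop}

\begin{proof}
Translate $z$ so that it passes near the basepoint. By Lemma~\ref{tree}, we can write $z$ as a boundary plus a sum of standard spheres, with polynomial bounds. Take the union of the supports of all these terms, and discard its components that miss $z$. The equation still holds, and each remaining sphere is now a translate of some $\pm y_m^{(i)}$ by an element of polynomial word length.

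By Lemma~\ref{move}(a,b), we can move each sphere to $y_m$ at polynomial cost. If $m\in S$, we fill it using (d). Otherwise $m=3^a5^b$, and we move it down to $y_{5^b}$ using (c). Cancelling pairs by (a), we reach
\begin{equation}\label{reduced}
z=\partial c+\sum_{b\in I}y_{5^b},
\end{equation}
where $\|c\|$ and all the numbers $5^b$ with $b\in I$ are polynomially bounded in $n$. After discarding the components of $c$ that are cycles, we may assume that $c$ lies within polynomial distance of the basepoint.

Next apply Lemma~\ref{small}, and then apply the radius estimate of Lemma~\ref{tree} to each summand. This gives a second decomposition $z=\partial c'+y'$. Here $y'$ is a sum of standard spheres whose heights have absolute value at most $C_1n^{1/k}$, and $c'$ lies within $Cn$ of the basepoint. We have no bound on $\|c'\|$, and we need none.

Suppose that $b\in I$ and $5^b>C_1n^{1/k}$. The boundary
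$$\partial(c'-c)=\sum_{b'\in I}y_{5^{b'}}-y'$$
lies in the vertex spaces, and $\chi_b$ takes the value $1$ on it. By Lemma~\ref{lower}, $r_b$ is at most a constant times the diameter of $c'-c$. So $r_b$ is polynomially bounded in $n$.

Now fill each $y_{5^b}$ in \eqref{reduced} at cost $Cr_b^{k+1}$. The terms with $5^b>C_1n^{1/k}$ have polynomial total cost, and the remaining terms give the stated sum. None of the exponents used depends on $S$.
\end{proof}

\subsection{Prescribing the function}\label{proofFP}

\begin{proof}[Proof of Theorem~\ref{mainFP}]
Take $d$ from Proposition~\ref{upper}. Lemma~\ref{super} shows that (ii) and (iii) each imply (i); note that $G$ is infinite, since $f$ is superlinear.

Assume (i). Replacing $f$ by an equivalent function, we may suppose that it is superadditive and that $f(n)\ge n^d$. Let $a(b)$ be the least positive integer $a$ with $(3^a5^b)^{k+1}\ge f(5^{bk})$. Since $f(5^{bk})\ge5^{b(k+1)}$, we have
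$$f(5^{bk})\le r_b^{k+1}\le3^{k+1}f(5^{bk}).$$
Let $G$ be the resulting group.

The cycle $y_{5^b}$ has norm at most $C5^{bk}$, and Lemma~\ref{lower} gives
\begin{equation}\label{hard}
FV_G(y_{5^b})\ge f(5^{bk})/C.
\end{equation}
Hence $f\preceq FV^{k+1}_G$.

By superadditivity, the numbers $f(5^{bk})$ grow at least geometrically. So Proposition~\ref{upper} bounds the filling volume of a connected cycle of norm $n$ by $Cf(Cn)$. Summing over components and using superadditivity again gives the same bound for every cycle. Thus $FV_G^{k+1}\asymp f$, which is (ii).

For (iii), let $\Gamma$ be the HNN extension of $G$ whose stable letter conjugates $E_2=P$ onto $\phi_5(P)\subset E_2$. Form the tree of spaces with vertex space $X_G$ and edge space $X_P$. These are $k$-acyclic and $(k-1)$-acyclic respectively, so by the Mayer--Vietoris sequence the result gives a model for $\Gamma$.

The cylinder on $y_m$ is a homology of norm at most $C|m|^k$ between translates of $y_m$ and $y_{5m}$. Stacking such cylinders, and filling $y_1$ once, gives $FV_\Gamma(y_{5^b})\le C5^{bk}$. Together with \eqref{hard}, this shows that
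$$f\preceq\VolD^{k+1}_{(\Gamma,G)}\le FV_G^{k+1}\preceq f.\qedhere$$
\end{proof}

\subsection{Finite presentations}\label{fp}

The only infinite family of relations in $G$ is the one in \eqref{pres}. When $S$ is decidable, we can arrange for all of these relations to follow from finitely many.

\begin{lemma}\label{machine}
Suppose that $b\mapsto a(b)$ is computable. Then there are a set $S^+\subset\Omega$, an affine map $\lambda_0$, and finitely many pairs $(\lambda_e,\lambda_e')$ of affine maps with the following properties. First, $\lambda_0^{-1}(S^+)=S$. Second, $S^+$ is a single class of the equivalence relation on $\Omega$ generated by $\lambda_e(m)\sim\lambda_e'(m)$, for all $e$ and all $m\in\Omega$.
\end{lemma}

\begin{proof}
Consider deterministic machines with finitely many states and one register $N\in\Z$. Each state has a modulus $p$. For each residue $\varrho$ modulo $p$, it has an instruction that replaces $N=pM+\varrho$ by $p'M+\varrho'$, with $p'\ge1$, and specifies the next state. In the accepting state, the machine replaces $N$ by $N+1$ and stays in that state.

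Such a machine can multiply $N$ by a prime, test divisibility by a prime, and divide by that prime. It can therefore simulate a counter machine on the exponents of finitely many primes in $N$. Choose a counter machine \cite{minsky} that decides from $(a,b)$ whether $a\ge a(b)$ and then empties its counters. Store $a$ and $b$ as the exponents of $3$ and $5$, and use further odd primes for the auxiliary counters. On an odd input $N=m$, proceed as follows.
\begin{enumerate}
\item Accept if an auxiliary prime divides $N$.
\item Otherwise $N=3^a5^bw$, with $w$ prime to all the counter primes. Run the counter machine, and accept if $a\ge a(b)$.
\item Now $N=w$. Subtract $1$, then halve $N$ for as long as it is even, and accept if it becomes odd.
\end{enumerate}
The last step accepts exactly when $w\ne1$. So the machine accepts $m$ if and only if $m\in S$.

Number the states $0,\dots,\tau-1$, and encode the configuration with register $N$ and state $\nu$ by $2(\tau N+\nu)+1$. The input configurations are given by an affine map $\lambda_0$. Each instruction gives a pair $(\lambda_e,\lambda_e')$, which sends $2M+1$ to the configurations before and after that instruction.

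Let $S^+$ consist of the configurations from which the accepting state is reached. Since the machine is deterministic, a configuration lies in $S^+$ if and only if its successor does. So $S^+$ is a union of classes. All configurations in the accepting state are equivalent, so it is a single class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainF}]
Since $\delta^{(k)}\asymp FV^{k+1}$, Lemma~\ref{super} again shows that (i) is necessary.

Assume (i). Replace $f$ by the computable function
$$n\mapsto n^d+\max\Big\{\sum f(n_i):n_i\ge1,\ \sum n_i=n\Big\},$$
taking $d$ to be an integer. This is superadditive, and by (i) it is equivalent to $f$. The sequence $a(b)$ of \S\ref{proofFP} is then computable. Let $G$ be the corresponding group, and apply Lemma~\ref{machine}.

We form a graph of groups with one vertex group $G$, and with a vertex group $M_i=G_{K_i}(S^+)$ for each $i=1,\dots,u$. There are two kinds of edges.
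\begin{itemize}
\item Join $G$ to $M_i$ by an edge with group $G_{K_i}(S)$. This group embeds in $E\subset G$ through the inclusion $K_i\subset Y$, and in $M_i$ through $\lambda_0$.
\item For each $e$, attach a loop at $M_i$ with group $G_{K_i}(S_e)$, where $S_e=\lambda_e^{-1}(S^+)=(\lambda_e')^{-1}(S^+)$. This group embeds in $M_i$ through $\lambda_e$ and through $\lambda_e'$.
\end{itemize}
All of these maps are injective by Lemma~\ref{embed}. Let $G^+$ be the fundamental group.

We claim that $G^+$ is finitely presented. The groups $P$, $B$, $G_Y(\emptyset)$ and $G_{K_i}(\emptyset)$ are finitely presented, and all the edge groups, including those used to build $G$, are finitely generated. So $G^+$ has a presentation with finitely many relations apart from those of \eqref{pres}. The latter kill $\Pi_m$ in $G_Y(\emptyset)$ for $m\in S$, and kill $\Pi_m$ in each $G_{K_i}(\emptyset)$ for $m\in S^+$.

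Of these, keep only the finitely many relations that kill $\Pi_{m_0}\subset G_{K_i}(\emptyset)$ for one fixed $m_0\in S^+$ and each $i$. By Lemma~\ref{embed}, the loop relations make $\Pi_{\lambda_e(m)}$ conjugate to $\Pi_{\lambda'_e(m)}$. Since $S^+$ is a single class, every $\Pi_m$ with $m\in S^+$ dies in the image of $G_{K_i}(\emptyset)$. The edge from $G$ to $M_i$ then kills the image of $\pi_1K_i$ in $\Pi_m\subset G_Y(\emptyset)$, for every $m\in S$. By Lemma~\ref{Y}(iii), these images normally generate $\Pi_m$. So all the omitted relations follow, and the claim holds.

Next we construct a model for $G^+$. For $G$, use $C_*(X_G)$. For every other vertex or edge group, use the chains on its level set, which is two-dimensional and acyclic by Lemma~\ref{Y}(iii). Choose equivariant chain maps from the edge complexes to the vertex complexes. Induce everything up to $G^+$, and take the mapping cone of the difference of the two end maps. This is the algebraic form of a tree of spaces, and it is a model by the Mayer--Vietoris sequence. Thus $G^+$ is of type $F_{k+1}$.

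In this model, the only cells of dimension at least three outside the copies of $X_G$ are the $3$-cells coming from $2$-cells of the edge complexes. The part of a $3$-cycle over an edge is a $2$-cycle in a two-dimensional acyclic complex, so it is zero. As $k\ge3$, every $k$-cycle is therefore a sum of cycles in the disjoint copies of $X_G$. Every $(k+1)$-cell also lies in one of these copies. It follows that \eqref{hard} still holds in $G^+$, and, by superadditivity, that
$$\delta^{(k)}_{G^+}\asymp FV^{k+1}_{G^+}=FV^{k+1}_G\asymp f.$$
This proves (ii).

For (iii), let $\Gamma^+$ be the HNN extension of $G^+$ that conjugates $E_2$ onto $\phi_5(E_2)$. It is finitely presented. The argument of \S\ref{proofFP} applies without change, and shows that $\Gamma^+$ is of type $FP_{k+1}$ and that $\VolD^{k+1}_{(\Gamma^+,G^+)}\asymp f$.
\end{proof}

The threshold $n^d$ enters only through the polynomial term in Proposition~\ref{upper}. The density theorem of \cite{bf} shows that higher dimensions have no analogue of the gap between linear and quadratic Dehn functions. This suggests the following question.

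\begin{question}
Do Theorems~\ref{mainF} and~\ref{mainFP} hold with $d=1$?
\end{question}

\end{document}
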